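# Minimum-length coordinated motion of unit discs in the empty plane is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider collision-free motions of congruent discs in a plane without obstacles, measured by the total distance travelled by the centres. For two robots, Kirkpatrick and Liu showed that a few segments and arcs always suffice and that the optimal length has a closed form. We prove that no such description exists for a sufficiently large fixed number of discs. It is undecidable whether the discs can be taken from one rational configuration to another with total length at most $a+b\pi$, for rational $a$ and $b$. This holds even when the initial configuration and all but two of the goal positions are fixed. The optimal length is not definable in any o-minimal structure, and in some instances every optimal motion needs infinitely many pieces. For a suitable convex centrally-symmetric robot in place of the disc, the problem is undecidable with a rational length bound.

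## 1 Introduction

Several robots translate in the plane. Each must reach a prescribed goal, and no two may ever overlap. We ask for such a coordinated motion in which the lengths of the robots' paths have the smallest possible sum. We first recall what is known about finding any motion at all, and then turn to shortest ones.

Feasibility is a connectivity question about a semi-algebraic set. Schwartz and Sharir [21] showed that it is decidable for any number of robots, and Canny [10] placed it in PSPACE. It is PSPACE-hard for rectangles in a box [15] and for unit discs in a polygon with holes [1].

There is no comparable general method for optimality, and much of the work on it concerns approximation. Solovey et al. [22] obtain an additive guarantee for well-separated unlabelled discs. Agarwal et al. [5] give an approximation scheme for two squares among polygonal obstacles, and later work treats more robots [6, 8]. An exact algorithm is known for two squares in a rectilinear environment under the $L_1$ metric [4]. With curved boundaries, even comparing two lengths is delicate: Chang et al. [11] use transcendental number theory to show that the shortest path of one point among disc obstacles is computable. See [2] for open problems.

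The most complete results concern two robots and no obstacles. Building on the analysis of rod motions by Icking et al. [16], Kirkpatrick and Liu characterized shortest motions of two discs [18], and Esteban et al. [13] did so for two squares. Kirkpatrick and Liu [19] then treated any two convex centrally-symmetric (CCS) robots. Their optimal paths have at most six simple pieces, the robots can move one at a time, and the optimal length is given by a formula. Kamm et al. [17] recently characterized optimal two-robot motions for an acceleration cost.

These results suggest that each fixed number of robots might be handled by a finite, if enormous, case analysis. For convex polygonal robots this is true (Observation 7.2). We show that for discs it is false, and that no algorithm can take the place of the case analysis. We know of no earlier undecidability result for the total-length objective, with or without obstacles.

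### 1.1 Our contributions

Write $d(S,T)$ for the minimum total length of a collision-free motion from configuration $S$ to configuration $T$ in the obstacle-free plane. A configuration is *rational* if all its centres have rational coordinates.

**Theorem 1.1.** *There are integers $k$ and $b$ and a rational configuration $S$ of $k$ discs of unit diameter for which the following problem is undecidable, and in fact $\Pi^0_1$-complete: given a rational configuration $T$ and a rational number $a$, is $d(S,T)\le a+b\pi$? This remains true with the goals of all but two discs fixed in advance.*

In our instances the discs are divided into groups of one or two, and $a+b\pi$ is the sum of the optimal lengths of the groups taken alone. So it is undecidable whether optimal one- and two-robot motions can be combined without collisions. The term $b\pi$ comes from the lengths of circular arcs, and it disappears for a different shape.

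**Theorem 1.2.** *There are a semi-algebraic CCS robot and an integer $k$ such that, for $k$ translates of this robot, it is undecidable whether $d(S,T)\le a$, given rational $S$, $T$ and $a$.*

The structural conclusions of the two-robot theory fail as well.

**Theorem 1.3.** *Let $S$ be the configuration of Theorem 1.1.*

1. *The function $T\mapsto d(S,T)$ is not definable in any o-minimal expansion of the real field.*
2. *There is a rational $T$ such that, in every optimal motion from $S$ to $T$, the trace of some disc is not a finite union of compact regular $C^2$ arcs. No optimal motion from $S$ to $T$ consists of finitely many moves of one disc at a time.*

The constant $k$ is large, and we have not estimated it. For discs with a purely rational length bound, we leave decidability open.

Our starting point is the observation in [19] that two touching discs may have a continuum of optimal motions, associated with curves of constant width. We use such a pair as a mechanical integrator. Several other ingredients have precedents. Abrahamsen, Miltzow and Seiferth [3] transmit, add and cross small displacements of touching pieces in their work on packing. Asarin and Maler [7] compress infinite computations into bounded time. Encoding a tape by real numbers goes back to Moore [20], and Blondel et al. [9] combine such an encoding with Hooper's theorem [14], as we do.

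Section 2 describes the optimal motions of a touching pair. Section 3 states three reductions and derives Theorem 1.1 from them. Sections 4–6 prove the reductions, and Section 7 proves Theorems 1.2 and 1.3.

## 2 Background

Discs are open, have diameter 1, and are identified with their centres.

**Definition 2.1.** A *configuration* is a tuple of points at pairwise distance at least 1. A *co-motion* is a continuous rectifiable path of configurations. Its *length* is the sum of the lengths of the individual paths.

The minimum $d(S,T)$ is attained, by the Arzelà–Ascoli theorem.

**Definition 2.2.** A *grouping* of an instance $(S,T)$ partitions the discs into single discs, called *sliders*, and pairs, called *wheels*. A wheel consists of a *hub* $A$ and a *mate* $B$ such that $B-A=(0,1)$ in $S$ and $B-A=(-\sin\theta^*,\cos\theta^*)$ in $T$, for some *angle* $\theta^*\in[0,\pi/2)$.

The *bound* $L$ of the grouping is the sum of the angles of the wheels and the start-to-goal distances of the sliders. A co-motion from $S$ to $T$ is *tight* if its length is $L$.

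We write the displacement of a hub as $(x_A,y_A)$ and that of its mate as $(-x_B,-y_B)$. A half-turn of the plane exchanges the two roles.

**Lemma 2.3.** *Every co-motion from $S$ to $T$ has length at least $L$. It is tight if and only if every slider moves monotonically along a segment and, in every wheel, $x_A$ and $x_B$ are nondecreasing and*
$$
\sin\theta=x_A+x_B,\qquad dy_A=\tan\theta\,dx_A,\qquad dy_B=\tan\theta\,dx_B, \tag{1}
$$
*with $0\le\theta<\pi/2$. Moreover, any continuous nondecreasing $x_A,x_B$ that start at $0$ and have sum less than $1$ define, through (1), a tight motion of an isolated wheel.*

*Proof.* The claim for sliders is clear. Parameterize the co-motion by length. For a wheel put $Z=B-A=r(-\sin\theta,\cos\theta)$, where $r\ge1$ and $\theta$ is continuous and starts at $0$. Almost everywhere,
$$|\dot A|+|\dot B|\ \ge\ |\dot Z|\ =\ \sqrt{\dot r^2+r^2\dot\theta^2}\ \ge\ |\dot\theta|,$$
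and $\int|\dot\theta|\ge\theta^*$. Equality holds throughout exactly when $r\equiv1$, the angle $\theta$ rises monotonically to $\theta^*$, and $\dot A$ and $-\dot B$ are nonnegative multiples of $(\cos\theta,\sin\theta)$. This gives (1).

Conversely, (1) implies $y_A+y_B=1-\cos\theta$, so the discs stay in contact. Their total length is $\int\sec\theta\,d(\sin\theta)=\int d\theta$. ∎

A *crank* is a wheel in which one disc has its goal at its start. In a tight co-motion that disc is stationary, and the other rolls around it.

**Lemma 2.4.** *Fix $\vartheta\in(0,\pi/2)$, and let $W_\vartheta$ be the placement of a wheel obtained by rotating it through $\vartheta$ about its midpoint. Every tight motion of the wheel through a sufficiently small angle extends to a tight motion ending at $W_\vartheta$.*

*Proof.* Suppose the angle reached is $\theta'<\vartheta/2$, so the hub has moved at most $\theta'$. Continue with $dA=\lambda\,(\cos\theta,\sin\theta)\,d\theta$, where $\lambda=\lambda_1$ on $[\theta',\vartheta/2]$ and $\lambda=\lambda_2$ on $[\vartheta/2,\vartheta]$. This motion is tight if $\lambda_1,\lambda_2\in[0,1]$. Ending at $W_\vartheta$ is a nonsingular linear system in $(\lambda_1,\lambda_2)$, whose solution tends to $(\frac12,\frac12)$ as $\theta'\to0$. ∎

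Call an angle *rational* if its sine and cosine are rational. Call a rational number $s$ *Pythagorean* if $\sqrt{1+s^2}$ is rational. Both sets are dense, and the rational angles form a group.

## 3 The general approach

By (1), the sideways displacement of a hub is, to leading order, the integral $\int(x_A+x_B)\,dx_A$. We join wheels by chains of touching discs, each pushing the next. A closed chain imposes an inequality between such integrals. These inequalities can force one disc to stand still while another is too far ahead, which is enough to build a memory.

The resulting machine performs one step each time the displacements double. Infinitely many steps therefore accumulate at the start of the motion.

We pass through two abstractions. The first records the leading terms of the contact constraints.

**Definition 3.1.** The vertices of a *network* are sliders, hubs and mates. Each hub or mate $v$ is joined by an undirected edge to its partner $\bar v$. A wheel has six *ports*, listed here in counter-clockwise order. A slider has the four ports of a hub.

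| port | direction from its vertex | slope |
|---|---|---|
| upper out-port of the hub | $(12,5)/13$ | $5/12$ |
| in-port of the mate | $(3,4)/5$ | $4/3$ |
| out-port of the mate | $(-3,4)/5$ | $-4/3$ |
| upper in-port of the hub | $(-12,5)/13$ | $-5/12$ |
| lower in-port of the hub | $(-3,-4)/5$ | $4/3$ |
| lower out-port of the hub | $(3,-4)/5$ | $-4/3$ |

An *arc* $e$ leads from an out-port, of slope $s_e$, to an in-port, of slope $s'_e$, and has a rational *weight* $\kappa_e$. Each port is used at most once. The network is finite and is drawn without crossings, respecting the order of the ports.

Two arcs that lie on no directed cycle are distinguished as *dials*. They have variable *gains* $g=(g_1,g_2)\in[\frac12,2]^2$. Every other arc has gain $g_e=1$.

**Definition 3.2.** Let each vertex $v$ have a nondecreasing 1-Lipschitz function $x_v(\tau)$, $\tau\ge0$, with $x_v(0)=0$ and $\sum_vx_v$ unbounded. Put $y_v=0$ for sliders and $y_v=\int_0^\tau(x_v+x_{\bar v})\,dx_v$ otherwise. The *cost* of an arc $e$ from $v$ to $w$ is
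$$c_e=s_ey_v-s'_ey_w-\kappa_ex_v^2 .$$
The functions form a *schedule* if, at all times,

- **(N1)** $g_ex_v\le x_w$ for every arc $e$ from $v$ to $w$, and
- **(N2)** every directed cycle has total cost at most $0$.

A schedule is *$\delta$-steady* if $x_v(\tau)\ge\delta\tau$ for all $v$ and $\tau$.

**Observation 3.3.** By (N1), all vertices of a strongly connected component have the same function $x_v$. Condition (N2) holds at a given time if and only if there are *potentials* $a_v$ with $a_v+c_e\le a_w$ for every arc $e$ from $v$ to $w$ inside a component. When (N2) holds, one can take $a_w$ to be the largest cost of a simple, possibly empty, path that lies in the component and ends at $w$.

**Lemma 3.4.** *For every network and every $\delta>0$ there are a rational configuration $S$, configurations $T(g)$ for $g\in[\frac12,2]^2$, and a grouping with bound $L(g)$, with the following properties.*

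- *(a) If there is a tight co-motion from $S$ to $T(g)$, then there is a schedule with gains $g$.*
- *(b) If there is a $\delta$-steady schedule with gains $g$, then there is a tight co-motion from $S$ to $T(g)$.*
- *(c) $T(g)$ is affine in $g$ with rational coefficients, and only two of its centres depend on $g$. For some rationals $l_0,l_1,l_2$ and some integer $b$,*
$$L(g)=l_0+l_1\sqrt{1+(4g_1/3)^2}+l_2\sqrt{1+(4g_2/3)^2}+b\pi .$$

The second abstraction has no geometry.

**Definition 3.5.** A *guarded system* has unknowns $X=(X_1,\dots,X_n)$, finitely many *equations* $\ell=0$, and finitely many *rules* $\ell\dashv m$. Here $\ell$ and $m$ are homogeneous rational linear forms in $(t,X)$. The form $\ell$ in a rule is its *guard*.

A *solution* is a Lipschitz function $X(t)$, $t\ge0$, with $X(0)=0$, that satisfies the equations and the rules. The rule $\ell\dashv m$ requires $m$ to be locally constant wherever $\ell>0$.

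A solution has *input in $I$* if $X_1(t)/t\in I$ for all $t>0$. It is *$\Lambda$-tame* if it is $\Lambda$-Lipschitz and, for every $t$, each guard is nonpositive on a subset of $[0,t]$ of measure at least $t/\Lambda$.

**Lemma 3.6.** *For every guarded system and every $\Lambda\ge1$ there are a network, a number $\delta>0$ and a rational $\varepsilon\in(0,\frac12]$ such that the following hold, where*
$$I(g)=\Big\{q:\ \frac{g_1-1}{2\varepsilon}\le q\le\frac{1/g_2-1}{2\varepsilon}\Big\}.$$

- *(a) If there is a schedule with gains $g$, then there is a solution with input in $I(g)$.*
- *(b) If there is a $\Lambda$-tame solution with input in $I(g)$, then there is a $\delta$-steady schedule with gains $g$.*

A Turing machine is *immortal* if it runs for ever from some state and some contents of its bi-infinite tape. Hooper [14] proved that immortality is undecidable, by a reduction from non-halting. In particular it is $\Pi^0_1$-hard.

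**Lemma 3.7.** *There are a guarded system $\mathcal G$, a constant $\Lambda$, and an algorithm that assigns to each Turing machine $M$ a nondegenerate closed rational interval $I_M\subset(0,1)$, such that:*

- *(a) if $\mathcal G$ has a solution with input in $I_M$, then $M$ is immortal;*
- *(b) if $M$ is immortal and $q\in I_M$, then $\mathcal G$ has a $\Lambda$-tame solution with $X_1=qt$.*

*The interval $I_M$ can be chosen arbitrarily close to $0$. One unknown $\alpha_0$ of $\mathcal G$ is not a linear function of $t$ in any solution.*

*Proof of Theorem 1.1.* Apply Lemma 3.6 to $\mathcal G$, and Lemma 3.4 to the resulting network. This fixes $k$, $S$, $b$ and $\varepsilon$.

Given $M$, find $g\in[\frac12,2]^2$ such that $4g_1/3$ and $4g_2/3$ are Pythagorean and $\emptyset\ne I(g)\subseteq I_M$. By density, a search succeeds. Then $T(g)$ is rational, and $L(g)=a+b\pi$ with $a$ rational.

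If $d(S,T(g))\le L(g)$, an optimal co-motion is tight, and parts (a) of the three lemmas show that $M$ is immortal. If $M$ is immortal, pick $q\in I(g)$; parts (b) then give a tight co-motion. This proves $\Pi^0_1$-hardness.

For membership, note that $d(S,T)\le L$ if and only if, for every rational $L'>L$ and every $n$, there are configurations $S=S_0,\dots,S_n=T$ with total displacement at most $L'/n$ between consecutive ones. Sufficiency follows by applying the Arzelà–Ascoli theorem to the linear interpolants. Each of these conditions is a first-order sentence about the reals, and so is decidable. ∎

## 4 The proof of Lemma 3.4

### 4.1 Contacts

A slider with *velocity* $v$ and *progress* $z\ge0$ has displacement $zv$. Suppose that two sliders touch in $S$, that $\nu$ is the unit vector from the first to the second, and that their velocities $v,w$ have positive inner product with $\nu$. For small progresses $z,z'$ they are disjoint exactly when $z'\ge f(z)$, where $f$ is analytic and increasing and $f(0)=0$. We call $f$ the *transfer function*. Transfer functions compose along a chain.

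We say that $f$ has *signature* $(\kappa,\gamma)$ if
$$1/f(z)=1/z+\kappa+\gamma z+O(z^2).$$
Then $f(z)=z-\kappa z^2+(\kappa^2-\gamma)z^3+O(z^4)$. Signatures add under composition.

**Observation 4.1.** If $\nu\cdot v=\nu\cdot w=p>0$, the contact has signature
$$\kappa=\frac{|v-w|^2}{2p},\qquad \gamma=\kappa\,\frac{|v|^2-|w|^2}{2p}.$$
Indeed, the equation $|\nu+fw-zv|^2=1$ can be written as
$$2p\Big(\frac1f-\frac1z\Big)=|v|^2\frac zf+|w|^2\frac fz-2\,v\cdot w,$$
and $z/f=1+\kappa z+O(z^2)$. If $v=w$, then $f$ is the identity.

**Observation 4.2.** Let a disc with small displacement $(x,y)$ initially touch a slider of velocity $(1,0)$, along a line of slope $s$. Solving the contact equation shows that they are disjoint exactly when the progress $z$ of the slider satisfies
$$z\ge x+sy+O(y^2)\ \ \text{(slider on the right)},\qquad z\le x+sy+O(y^2)\ \ \text{(slider on the left)}.$$
The error terms are analytic functions of $y$ alone. By (1), both right-hand sides are nondecreasing during a tight motion of a hub through a small angle. After a half-turn, the same statements apply to a mate.

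### 4.2 Wires

Consider a row of discs at consecutive lattice points, all with velocity $(1,0)$. We use three modifications of such a row.

1. Give one disc the velocity $(1,s)$, with $s$ Pythagorean. By Observation 4.1 this contributes the signature $(s^2,0)$.

2. Give two consecutive discs the velocities $(1,\frac34)$ and $(1,\frac43)$, in this order. This contributes a rational $\kappa$ and $\gamma=\gamma_0:=175/288$.

3. Replace a stretch of length 24 by 13 consecutive *dips*. In a dip, sliders of velocity $(1,0)$ at $(0,0)$ and $(\frac{24}{13},0)$ both touch the hub of a crank at $(\frac{12}{13},-\frac5{13})$. The stationary mate is at distance $\sqrt{208}/13>1$ from both sliders. The hub has $y=x^2/2+O(x^4)$. By Observation 4.2, a dip therefore transfers $x-\frac5{24}x^2+O(x^4)$ to $x+\frac5{24}x^2+O(x^4)$. Each dip has signature $(-\frac5{12},0)$.

**Claim 4.3.** *For every rational $\kappa$, some sequence of modifications 1 and 3 has signature $(\kappa,0)$.*

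*Proof.* The attainable values form an additive semigroup of rationals with elements of both signs, and hence a group. It contains $9=16(\frac34)^2$ and $16=9(\frac43)^2$, so it contains $\mathbb Z$. Taking $s=(j^2-1)/2j$ shows that it contains $4s^2=j^2-2+1/j^2$. So it contains $1/j^2$ for every positive integer $j$. ∎

A *brake* is modification 2 followed by modifications that cancel its $\kappa$. Its transfer function $f_*$ satisfies $0\le f_*(z)\le z-\gamma_0z^3/2$ on some interval $[0,z_1]$. For $n$ brakes in series, $z\in[0,z_1]$ and $z'\ge0$, we have
$$z\le z'+n\gamma_0z'^3/2\quad\Longrightarrow\quad f_*^n(z)\le z' . \tag{2}$$
Indeed, if $f_*^n(z)>z'$, then every iterate exceeds $z'$, so each brake subtracts at least $\gamma_0z'^3/2$, a contradiction. Thus brakes absorb errors of third order while leaving the first two orders unchanged.

### 4.3 The initial configuration

Place the vertices of the network as discs at lattice points, with each mate directly above its hub and with everything else far apart. Slider vertices have velocity $(1,0)$.

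From each port in use, lay a straight *lead* of touching discs in the direction of the port. It has 13 discs at an upper port and 20 at any other. Relative to the hub or slider, the leads end at the lattice points $(\pm12,5)$, $(\pm12,-16)$ and $(\pm12,17)$.

The five directions from a hub to its neighbours are pairwise more than $60^\circ$ apart. The centres in the mate's leads are at distance more than $1.4$ from those in the hub's leads. So no unintended contacts arise.

For each arc, join its two leads by discs at consecutive points of an axis-parallel lattice path that follows the plane drawing. The path continues each lead horizontally, away from its vertex, and has at least one vertical stretch. The resulting chain is the *wire* of the arc. We fix the sequence of turns of each wire. By spreading the drawing, we can then make the stretches as long and as well separated as we wish.

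Velocities point in the direction of travel along the wire:

- $(\pm1,0)$ on leads and horizontal stretches;
- $(0,\pm\frac43)$ on vertical stretches;
- at a corner, the sum of the two neighbouring velocities.

All these velocities have rational length, and Observation 4.1 applies at every contact within a wire.

For an arc $e$ that is not a dial, use Claim 4.3 on the last stretch to obtain a transfer function
$$F_e(z)=z-\kappa_ez^2+O(z^3).$$
If that stretch runs westward, the modifications are rotated by a half-turn.

For a dial, choose one corner at which the wire turns from horizontal to vertical, and multiply the vertical component of its velocity by $g_e$. Then $F_e(z)=g_ez+O(z^2)$, uniformly in $g$.

Finally, append $n$ brakes on the last stretch of every wire. We choose $n$ below. The transfer function of the whole wire is $f_*^n\circ F_e$, and $F_e$ does not depend on $n$.

The gaps between discs that do not touch are bounded below independently of $n$. So there is a $\rho\in(0,\frac1{10})$, independent of $n$ and $g$, such that for displacements below $\rho$ the contact inequalities above describe disjointness completely. We decrease $z_1$ so that an input in $[0,z_1]$ forces only displacements below $\rho$ inside a brake.

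Write $\hat x_v,\hat y_v$ for the actual displacement coordinates of a vertex $v$. For an arc $e$ from $v$ to $w$, Observation 4.2 gives a lower bound $\mathrm{out}_e$ on the progress of the first disc of the wire and an upper bound $\mathrm{in}_e$ on the progress of the last:
$$\mathrm{out}_e=\hat x_v+s_e\hat y_v+O(\hat y_v^2),\qquad \mathrm{in}_e=\hat x_w+s'_e\hat y_w+O(\hat y_w^2).$$
The wire fits between its two ends exactly when
$$f_*^n\big(F_e(\mathrm{out}_e)\big)\le \mathrm{in}_e . \tag{3}$$

### 4.4 The goal configuration

Choose a small rational angle $\vartheta>0$. Each wheel of the network has goal $W_\vartheta$, and each slider vertex has goal progress $\sin\vartheta$.

Now work along each wire. Give each disc a goal slightly beyond the position forced by the goal of its predecessor, taking the maximum over $g$ in the case of a dial. Use rational progress for sliders and rational angles for cranks. We take $\vartheta$ and the excesses so small that all displacements are below $\rho$ and the first brake receives an input below $z_1$. The choice of $\vartheta$ is independent of $n$.

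At the goal each $\mathrm{in}_e$ is a positive constant, while $f_*^n(z_1)\to0$ as $n\to\infty$. So for large $n$, and with small enough excesses inside the brakes, the last disc of each wire also respects its upper bound. This defines a configuration $T(g)$ for every $g$.

Add distant cranks with small rational angles so that the sum of all angles is a multiple of $\pi$. Only the goals of the two special corners depend on $g$, and part (c) of Lemma 3.4 follows.

### 4.5 From tight co-motions to schedules

Consider a tight co-motion. By Lemma 2.3 the $\hat x_v$ are nondecreasing. They are therefore 1-Lipschitz functions of $\tau=\sum_v\hat x_v$, where the sum is over the vertices of the network. For a hub or a mate, (1) gives
$$\hat y_v=\int_0^\tau(\hat x_v+\hat x_{\bar v})\,d\hat x_v+O(\tau^3).$$
From (3) we obtain $g_e\hat x_v\le\hat x_w+O(\tau^2)$ for every arc. For every arc other than a dial we obtain
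$$\hat x_v+s_e\hat y_v-\kappa_e\hat x_v^2\le\hat x_w+s'_e\hat y_w+O(\tau^3).$$
When these inequalities are summed around a directed cycle, the linear terms cancel. Thus (N1) holds up to $O(\tau^2)$ and (N2) holds up to $O(\tau^3)$.

As $j\to\infty$, a subsequence of the rescaled functions $j\,\hat x_v(\tau/j)$ converges locally uniformly to functions $x_v$ on $[0,\infty)$ with $\sum x_v=\tau$. The integrals converge too, because the functions are uniformly Lipschitz. Conditions (N1) and (N2) are homogeneous of degrees one and two, so the errors vanish in the limit. This proves (a).

### 4.6 From steady schedules to tight co-motions

Let $(x_v)$ be a $\delta$-steady schedule. All constants in this subsection are independent of the schedule, of $g$ and of $n$.

Take the potentials $a_v(\tau)$ given by maximal path costs in Observation 3.3. They are nonnegative and locally Lipschitz, with $a_v(0)=0$ and $|a_v'|\le C\tau$. Put
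$$\hat x_v=x_v+a_v+E_v\tau^2,$$
where the constant $E_v\ge C$ depends only on the component of $v$. These functions are nondecreasing, so for small $\tau$ they define tight motions of the vertices. Since $\hat x_v'=x_v'+O(\tau)$, we have $\hat y_v=y_v+O(\tau^3)$.

For an arc inside a component,
$$F_e(\mathrm{out}_e)-\mathrm{in}_e=a_v+c_e-a_w+O(\tau^3).$$
For an arc between components, (N1) gives
$$F_e(\mathrm{out}_e)-\mathrm{in}_e\le(2E_v-E_w+C')\tau^2+O(\tau^3),$$
where $C'$ does not depend on the constants $E$. Choose these constants in topological order of the components, so that the bracket is nonpositive. There are then $C''$ and $\tau_0>0$ such that, for every arc and all $\tau\le\tau_0$,
$$F_e(\mathrm{out}_e)\le\mathrm{in}_e+C''\tau^3\qquad\text{and}\qquad\mathrm{in}_e\ge\delta\tau/2 .$$

Decrease $\tau_0$ so that at time $\tau_0$ no slider vertex has passed its goal and Lemma 2.4 applies to every wheel of the network. After time $\tau_0$, take the vertices to their goals by tight motions. During this second stage $\mathrm{in}_e\ge\delta\tau_0/2$ and $F_e(\mathrm{out}_e)\le z_1$.

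Now fix $n$ large enough for Section 4.4 and so that
$$n\gamma_0(\delta/2)^3/2\ \ge\ \max\big(C'',\,z_1/\tau_0^3\big).$$
By (2), inequality (3) holds throughout both stages.

Let every wire disc advance only as far as its predecessor forces it. Its progress is then continuous and nondecreasing, and never exceeds its goal value. Once the vertices have arrived, move the discs of each wire to their goals, starting with the last disc and ending with the first. Every contact inequality is maintained, and the co-motion is tight by Lemma 2.3. This proves (b). ∎

## 5 The proof of Lemma 3.6

### 5.1 Levers

A *lever* consists of a wheel $(A,B)$, two sliders $w',w$, and arcs $B\to w'\to w\to A$, the last of which enters the upper in-port. These arcs and the edge $AB$ bound an empty face. The spare in-port of $w$ takes over the role of the upper in-port of $A$. The in-port of $B$ is the *inlet* of the lever, and the spare out-port of $w'$ is its *outlet*. A lever thus has the same six connections as a wheel, in the same cyclic order.

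The vertices $A$ and $w$ of every lever are called *main*, as are the sliders outside levers that are added in Sections 5.3 and 5.4. The main vertices will form one strongly connected component, which no arc leaves. We write $t$ for their common function. By (N1), every lever has $x_B\le t$.

Each lever has a rational *rate* $\beta$, equal to $\frac12$ unless stated otherwise. Its *signal* $X$ is defined by $x_B=\beta t+\varepsilon X$. Then
$$y_A=\frac{1+\beta}2\,t^2+12h,\qquad\text{where}\quad 12h=\varepsilon\int X\,dt .$$
We give each arc between main vertices the weight that cancels the terms $\frac{1+\beta}2t^2$ in its cost. The potential inequality of the arc then says that the *value* of its out-port is at most the value of its in-port. Here every port of a slider with potential $a$ has value $a$, and the ports of a hub with potential $a$ have the following values:
$$
\begin{array}{c|cc}
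 & \text{in} & \text{out}\\ \hline
\text{upper} & a-5h & a+5h\\
\text{lower} & a+16h & a-16h
\end{array}\tag{4}
$$
The slider $w$ of a lever merely passes on an inequality. Arcs that do not join two main vertices have weight $0$ unless stated otherwise.

### 5.2 Rules and input

We first make the quantities held fixed by the rules monotone. For each rule $\ell\dashv m$, add unknowns $m^+,m^-$ and the equation $m=m^+-m^-$. Replace the rule by $\ell\dashv m^+$ and $\ell\dashv m^-$.

Every solution of the new system solves the old one. Conversely, a $\Lambda$-tame solution of the old system extends by
$$m^-(t)=(1+\operatorname{Lip}m)\cdot\big|\{t'\in[0,t]:\ell(t')\le0\}\big|,\qquad m^+=m+m^- .$$
Both functions are nondecreasing and at least $t/\Lambda$. Their Lipschitz constants are bounded in terms of $\Lambda$ and the system.

The levers created in this subsection are called *terminals*. Whenever we prescribe the signal of a terminal, we add the corresponding linear equation to the system. All equations are enforced in Section 5.3.

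**Unknowns.** Create one terminal for each unknown, and identify the unknown with its signal. The rate is $0$ for the unknowns $m^\pm$.

**Rules.** For a rule $\ell\dashv m^\pm$, place four new wheels, with hubs $P_1,\dots,P_4$ from left to right, above the terminal of $m^\pm$. Form a directed cycle from the outlet of that terminal, through the upper ports of $P_1,\dots,P_4$, to its inlet. Give this cycle total weight $\frac13$.

Add two terminals of rate $\frac45$, with signals $\ell$ and $0$, and one of rate $1$, with signal $0$. Join the outlets of the first two to a new slider. From that slider, run a directed path through the mates $\bar P_4,\dots,\bar P_1$ to the inlet of the third. By (N1),
$$x_{\bar P_i}\ge\tfrac45t+\varepsilon\max(\ell,0). \tag{5}$$
All vertices of the cycle have the function $u=\varepsilon m^\pm$. The cost of the cycle is
$$
\frac56\sum_{i=1}^4\Big(\frac{u^2}2+\int x_{\bar P_i}\,du\Big)-\frac83\Big(\frac{u^2}2+\int t\,du\Big)-\frac{u^2}3
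=\frac56\sum_{i=1}^4\int\Big(x_{\bar P_i}-\frac45t\Big)du .
$$
By (5) the integrands are nonnegative, and they are positive where $\ell>0$. So (N2) forces $u$ to be locally constant where $\ell>0$. Conversely, if the rule is obeyed and (5) holds with equality, the cost is zero.

**Input.** Add two terminals with signal $0$. The first dial runs from the outlet of one of them to the inlet of the terminal of $X_1$. The second dial runs from the outlet of the terminal of $X_1$ to the inlet of the other. For the dials, (N1) reads
$$g_1\,t/2\le t/2+\varepsilon X_1,\qquad g_2\,(t/2+\varepsilon X_1)\le t/2 .$$
For $t>0$ this says that $X_1/t\in I(g)$.

**Opposites.** For each terminal created so far, add one more with the opposite signal.

Each connected piece built here is plane, and the four hub connections of each of its terminals lie on its outer face. Every vertex has a directed path to a main vertex that uses no dial.

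### 5.3 Linear equations

For now we allow arcs between main vertices to cross. We also allow a main slider any number of arcs. This is harmless, since such a slider can be replaced by a binary in-tree and a binary out-tree of sliders.

Create a slider $o$, and normalize potentials so that $a_o=0$. A *variable* is the potential of a further slider. Create a variable $\sigma_0$ and join it to $o$ in both directions, with weights $\pm\varepsilon/2$ chosen to force $\sigma_0=\varepsilon t^2/2$.

The values in (4) satisfy
$$a+5h=\tfrac{11}{21}(a-5h)+\tfrac{10}{21}(a+16h),\qquad a-5h=\tfrac{11}{21}(a+5h)+\tfrac{10}{21}(a-16h). \tag{6}$$
An *adder* is a lever whose lower out-port is unused. Its out-value is a weighted mean of its two in-values. A *splitter* is a lever whose lower in-port is unused. Its in-value is the same weighted mean of its two out-values. In both cases the two values being averaged can be prescribed freely, and they determine $a$ and $h$ linearly.

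After clearing denominators, any homogeneous rational linear inequality between variables takes the form $\sum_{i\in J}\sigma_i\le\sum_{i\in J'}\sigma_i$, for multisets $J$ and $J'$. Take $N\ge\max(|J|,|J'|,2)$.

A complete binary tree of adders of depth $N$ computes a weighted mean of its $2^N$ leaves. Exactly $N$ of the leaves have weight $(\frac{11}{21})^{N-1}\frac{10}{21}$. Feed the variables of $J$ into leaves of this weight, and feed $o$ into all other leaves. In the same way, build a tree of splitters that feeds the variables of $J'$ and $o$. Join the root of the first tree to the root of the second.

The potential inequalities now imply the desired inequality. If the latter is an equality, they can all be met with equality. An equation is imposed by two such constructions.

For each terminal $j$, create a variable $\sigma_j$. Create four more variables, and impose equations making them $-5$, $16$, $5$ and $-16$ times $\sigma_j/12$. Attach them, respectively, to the upper in-port, lower in-port, upper out-port and lower out-port of the terminal. By (4), the upper ports give $12h_j\le\sigma_j$ and the lower ports give $12h_j\ge\sigma_j$. Hence
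$$\sigma_j=\varepsilon\int X_j\,dt,\qquad\text{while}\qquad\sigma_0=\varepsilon\int t\,dt .$$
Conversely, with these values and potential $0$ at the hub, all four inequalities are equalities.

Finally, for each equation $\ell(t,X)=0$ among the signals of the terminals, impose $\ell(\sigma_0,\sigma)=0$. By adding trivial equations, we make every variable occur in some equation. Every tree has a leaf attached to $o$, so the main vertices are strongly connected.

### 5.4 Crossings

Draw the arcs of Section 5.3 in general position, outside the levers and the pieces of Section 5.2. Subdivide them with sliders so that every crossed arc joins two sliders, has weight $0$, and is crossed only once.

Consider one crossing. After turning the picture, one arc runs from $p$ at the upper left to $p'$ at the lower right. The other runs from $q$ at the lower left to $q'$ at the upper right. Replace them by a splitter, a central lever and an adder, placed from left to right, together with two sliders $v$ and $v'$. The new arcs are as follows.

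- $q$ feeds the splitter. Both $p$ and the upper out-port of the splitter feed $v$.
- $v$ feeds the upper in-port of the central lever. The lower out-port of the splitter feeds its lower in-port.
- The upper out-port of the central lever feeds $v'$. Its lower out-port feeds the lower in-port of the adder.
- $v'$ feeds both $q'$ and the upper in-port of the adder. The adder feeds $p'$.

This drawing is plane: the arc $p\to v$ passes above the splitter, and the arc $v'\to q'$ passes above the adder. Strong connectivity is preserved. If $(a,h)$ belongs to the central lever, then (6) gives
$$a_p\le a-5h\le a_{p'},\qquad a_q\le a+5h\le a_{q'} .$$
So both original inequalities still hold. If they are equalities, solve $a-5h=a_p$ and $a+5h=a_q$. By (6), every new inequality can then be met with equality.

This completes the network. Only two of its weights depend on $\varepsilon$, and its structure does not.

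### 5.5 Correctness

*(a)* Take a schedule. Every $x_v$ is at most $t$, so $t(\tau)$ is unbounded. For each equation $\ell=0$ we have $\int_0^\tau\ell\,dt=0$ for all $\tau$. Since $\ell$ is continuous, it vanishes on the support of $dt$. It also vanishes at $\tau=0$.

Consider a maximal interval on which $t$ is constant. It is bounded, and the equations hold at both of its ends. The signals of a terminal and of its opposite are both nondecreasing on this interval, and their sum is zero at both ends. Hence both are constant on it.

The signals are therefore functions of $t$, and they satisfy the equations everywhere. They are Lipschitz in $t$, because $\beta t+\varepsilon X$ and $t/2-\varepsilon X$ are both nondecreasing. By Section 5.2 they obey the rules and have input in $I(g)$.

*(b)* Take a $\Lambda$-tame solution with input in $I(g)$, extended as in Section 5.2. Set $t=\tau$, and give the terminals their prescribed signals.

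Meet all inequalities of Sections 5.3 and 5.4 with equality. The value $h$ required of each remaining lever is then a fixed linear combination of $\sigma_0$ and the terminal variables $\sigma_j$. We realize it by a signal that is a fixed linear form in $t$ and the terminal signals, independent of $\varepsilon$. Thus (N2) holds in the main component.

Give each slider $w'$ the function of the mate in its lever. For each rule, give the hubs $P_i$ the function $u$. Give their mates, and the slider that feeds them, the right-hand side of (5). Then (N2) also holds on the cycles of the rules, which are the only other directed cycles.

If $\varepsilon$ is small enough in terms of $\Lambda$ and the system, all these functions are nondecreasing, 1-Lipschitz, and at least $\varepsilon t/\Lambda$. In particular they are at most $t$, and (N1) holds. We have a $\delta$-steady schedule with $\delta=\varepsilon/\Lambda$. ∎

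## 6 The proof of Lemma 3.7

### 6.1 A fixed interpreter

We store a binary stack as a number $z\in[0,1]$. Pushing a bit $i$ gives $(z+2i)/3$. Popping $i$ gives $3z-2i$, and is allowed only if the result lies in $[0,1]$. At most one bit can be popped from any given $z$. So $z$ determines a finite or infinite string of bits, on which these operations act in the usual way. With two stacks there are eight operations.

Encode the states and symbols of $M$ by binary words of a common length. Keep the tape to the left of the head on one stack. Keep the state and the rest of the tape on the other. For each triple of left neighbour, state and scanned symbol on which $M$ does not halt, write a *block* of operations that pops the triple and pushes the result of one step. Then $M$ is immortal if and only if some infinite sequence of blocks can be executed on some pair of stacks.

We use an alphabet of twelve letters. The letter $0$ is padding, and the letters $1,\dots,8$ name the operations. The others are $\mathsf{begin}=9$, $\mathsf{end}=10$ and $\mathsf{stop}=11$. *Reading* the letter $e$ from $r\in[0,1]$ replaces $r$ by $24r-2e$, and is allowed only if the result lies in $[0,1]$. Again, $r$ determines $e$.

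The interpreter has states $\xi\in[0,1]^5$. The coordinates are the two stacks, a program $r$, a timer, and a mode that is *idle* ($0$) or *active* ($1$). A step with parameter $q\in[0,1]$ reads a letter from $r$ and is of one of three kinds.

1. In idle mode, any letter except $\mathsf{stop}$ may be passed over. If it is $\mathsf{begin}$, the mode may become active. The timer increases by $q$.
2. In active mode, a letter $1,\dots,8$ is executed. The timer increases by $q$.
3. In active mode, the letter $\mathsf{end}$ causes a *restart*. The program is set to $q$, the timer to $0$, and the mode to idle.

Coordinates that are not mentioned stay unchanged, and the new state must lie in $[0,1]^5$. The set $R$ of all steps $(q,\xi,\xi')$ is a finite union of closed rational polytopes. It does not depend on $M$.

If $M$ has blocks $b_1,\dots,b_p$, form the word
$$0^N\ \mathsf{begin}\ b_1\ \mathsf{end}\ \cdots\ \mathsf{begin}\ b_p\ \mathsf{end}\ \mathsf{stop},$$
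with $N\ge1$ so large that the word has at most $24^N$ letters. Let $I_M$ be the set of numbers from which this word can be read. It is a nondegenerate closed rational interval in $(0,24^{-N}]$, and $N$ can be taken as large as we like.

**Claim 6.1.** *If $(q_j,\xi_j,\xi_{j+1})\in R$ and $q_j\in I_M$ for all $j\ge0$, then $M$ is immortal. If $M$ is immortal and $q\in I_M$, then there are states $\xi_j$ with $(q,\xi_j,\xi_{j+1})\in R$ for all $j\in\mathbb Z$.*

*Proof.* The timer cannot exceed $1$, and $\min I_M>0$. So an infinite sequence of steps contains infinitely many restarts. Between two consecutive restarts the interpreter reads the word from its beginning, cannot pass $\mathsf{stop}$, and executes exactly one block. Hence $M$ is immortal.

Conversely, an infinite run of $M$ gives an infinite sequence of steps, by selecting the appropriate block after each restart. The timer stays at most $1$ by the choice of $N$. Since $R$ is compact, a limit of shifts of this sequence is a bi-infinite sequence of steps. ∎

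### 6.2 A clock

The indices of $\alpha$, $\varphi$, $\psi$ and $Y$ below are taken modulo 3. Besides the input $X_1$, the system $\mathcal G$ has unknowns $\alpha_0,\alpha_1,\alpha_2$ with $\alpha_0+\alpha_1+\alpha_2=t$. Put $\varphi_i=2\alpha_{i+1}-\alpha_{i+2}$, so that the $\varphi_i$ also sum to $t$. Impose the rules
$$-\varphi_i\dashv t,\qquad \varphi_i\dashv\alpha_i .$$

The first rule says that $\varphi_i\ge0$. By the second, the $\varphi_i$ cannot all be positive, for then $t$ would be locally constant. So at each $t>0$, either one or two of them vanish.

While only $\varphi_i$ vanishes, we say that the clock is in *phase $i$*. Then $\alpha_{i+1}$ and $\alpha_{i+2}$ are constant. So $\varphi_{i+1}$ falls at rate $1$ and $\varphi_{i+2}$ rises at rate $2$, until $\varphi_{i+1}=0$.

Now consider a moment $t>0$ at which $\varphi_i=\varphi_{i+1}=0$. Nearby, $\alpha_{i+2}$ is constant, and $\varphi_{i+1}\ge0$ prevents $\alpha_i$ from exceeding its current value. Just after this moment, $\alpha_{i+1}$ has therefore increased, so $\varphi_i>0$. Thus phase $i+1$ begins.

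It follows that every solution passes through the phases cyclically, for ever. Number the phases consecutively, consistently with their types modulo 3, and let phase $j$ begin at time $t_j$. Since $\varphi_{j+1}(t_j)=t_j$, we have $t_{j+1}=2t_j$. In particular, $\alpha_0$ is not a linear function of $t$.

Put $\psi_i=t-\varphi_{i+1}$. During phases $j$, $j+1$ and $j+2$, the function $\psi_j$ equals $2(t-t_j)$, $t$ and $t_{j+3}-t$, respectively. So $\psi_i$ vanishes at the times $t_j$ with $j\equiv i$, and it is at least the distance from $t$ to the nearest such time.

### 6.3 Running the interpreter

Add three vectors $Y_0,Y_1,Y_2$ of five unknowns each. Impose the rule $\varphi_i\dashv y$ for each coordinate $y$ of $Y_i$.

By distributivity, membership in $R$ is a finite conjunction of *clauses* of the form "$\lambda_1\le0$ or $\dots$ or $\lambda_p\le0$", where the $\lambda_r$ are rational affine functions. For each clause and each $i\in\{0,1,2\}$, define the homogeneous linear forms
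$$\ell_r=t\,\lambda_r\Big(\frac{X_1}t,\ \frac{Y_i}t,\ \frac{Y_{i+1}}{2t}\Big).$$
Add unknowns $w_1,\dots,w_p$, the equation $\sum_r w_r=t$, and the rules
$$\ell_r-H\psi_i\ \dashv\ w_r\qquad(r=1,\dots,p). \tag{7}$$
The integer $H$ is fixed below. This completes $\mathcal G$.

*(a)* Take a solution with input in $I_M$. Since $\sum w_r=t$, at every time at least one guard in each family (7) is nonpositive. At time $t_j$ we have $\psi_j=0$, so every clause holds, and
$$\Big(\frac{X_1(t_j)}{t_j},\ \frac{Y_j(t_j)}{t_j},\ \frac{Y_{j+1}(t_j)}{2t_j}\Big)\in R .$$
Put $\xi_j=Y_j(t_j)/t_j$. The vector $Y_{j+1}$ is constant during phase $j$, and $t_{j+1}=2t_j$. So the last entry above is $\xi_{j+1}$. By Claim 6.1, $M$ is immortal.

*(b)* Take the bi-infinite sequence $(\xi_j)$ of Claim 6.1, and put $X_1=qt$ and $t_j=2^j$. Let $(\alpha_j,\alpha_{j+1},\alpha_{j+2})$ equal $(1,2,4)\,t_j/7$ at time $t_j$, and interpolate linearly. During phase $j$, move $Y_j$ linearly from $t_j\xi_j$ to $8t_j\xi_{j+3}$, and keep the other two vectors constant.

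These functions tend to $0$ as $t\to0$, and every coordinate is 8-Lipschitz. So all the forms $\ell_r$ are $H$-Lipschitz in $t$, for an integer $H$ that depends only on $R$. This is the $H$ used in (7).

For each family (7) and each time $t$, take the nearest $t_j$ with $j\equiv i$. Choose an index $r$ with $\ell_r(t_j)\le0$, using the same choice for all times assigned to this $t_j$. Then
$$\ell_r(t)\le H|t-t_j|\le H\psi_i(t).$$
So we may let this $w_r$ grow at unit rate while the others rest. This gives a solution.

It remains to check tameness. Throughout every phase of type $i+1$ we have $\psi_i=t$ and $\ell_r\le Ht$, so all guards in (7) are nonpositive. The guard $\varphi_i$ vanishes throughout every phase of type $i$, and $-\varphi_i$ is never positive. Every interval $[0,t]$ contains a complete phase of each type of length at least $t/16$. The solution is therefore $\Lambda$-tame for a constant $\Lambda$. ∎

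## 7 Further consequences

### 7.1 The form of optimal co-motions

An expansion of the real field is *o-minimal* if each of its definable subsets of $\mathbb R$ is a finite union of points and intervals. One such structure defines every function built by finitely many case distinctions from algebraic operations, exponentials, logarithms and inverse trigonometric functions [12]. This includes the optimal length for two discs.

*Proof of Theorem 1.3.* For $q\in(0,1)$ put $g(q)=\big(1+2\varepsilon q,\ 1/(1+2\varepsilon q)\big)$, so that $I(g(q))=\{q\}$. If $d(S,\cdot)$ were definable, then by Lemma 3.4(c) so would be the set
$$\{q\in(0,1):\ d(S,T(g(q)))=L(g(q))\}.$$
This set contains $I_M$ when $M$ is immortal, and is disjoint from $I_M$ otherwise. Intervals of both kinds occur arbitrarily close to $0$. So the set is not a finite union of points and intervals, which proves part 1.

For part 2, take the rational instance assigned to an immortal machine. Every optimal co-motion is tight. Consider the hub $A$ of the terminal for $\alpha_0$, and suppose that $\hat y_A/\hat x_A^2$ has a limit $\mu\in[0,\infty]$ as $\hat x_A\to0^+$. Then the schedule obtained in Section 4.5 has $y_A/t^2=\mu$ whenever $t>0$. But
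$$y_A=\tfrac34t^2+\varepsilon\int\alpha_0\,dt .$$
So $\alpha_0$ would be linear in $t$, contrary to Lemma 3.7.

The limit therefore does not exist, and no initial piece of the trace of $A$ is a regular $C^2$ arc. Finally, whenever $A$ moves alone in a tight co-motion, it follows a circle about its mate. So finitely many such moves cannot suffice. ∎

### 7.2 Rational length bounds

*Proof of Theorem 1.2.* For small $|\theta|$, consider the convex arc
$$Z(\theta)=\Big(-\sin\theta+\tfrac23\sin^3\theta,\ \ \tfrac43-\cos\theta+\tfrac23\cos^3\theta\Big).$$
It satisfies
$$Z(0)=(0,1),\qquad Z'(\theta)=-\cos2\theta\,(\cos\theta,\sin\theta),\qquad |Z(\theta)|^2=1-\theta^4/3+O(\theta^6).$$
Its length from $0$ to $\theta$ is $\sin\theta\cos\theta$. At rational angles, both the point and this length are rational.

All contacts in $S$ have one of the directions $(\pm1,0)$, $(0,\pm1)$, $(\pm12,\pm5)/13$ and $(\pm3,\pm4)/5$. Rotate a short symmetric piece of the arc to each of these directions, and let $Q$ be the convex hull of the twelve pieces. If the pieces are short enough, then $Q$ lies in the closed disc of radius 1 and has each piece on its boundary. It is semi-algebraic and centrally symmetric.

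The robot is the interior of $\frac12Q$. Two translates overlap exactly when the difference of their centres lies in the interior of $Q$. The shape of the robot entered our proof only in Sections 2 and 4, which change as follows. We keep all angles small enough to stay within the pieces.

In Lemma 2.3, the unique shortest path from $Z(0)$ to $Z(\theta^*)$ that avoids the interior of $Q$ is the boundary arc. So a wheel contributes $\sin\theta^*\cos\theta^*$ to the bound. The first equation of (1) becomes $\sin\theta-\frac23\sin^3\theta=x_A+x_B$, and the other two are unchanged. Hence $\tan\theta$ still equals $x_A+x_B$ up to an error of third order.

In Lemma 2.4, let $W_\vartheta$ be the placement reached at angle $\vartheta$ by keeping $x_A=x_B$, and insert the factor $\cos2\theta$ in $dA$. The proof is otherwise the same.

In Section 4, every contact equation changes only by terms of fourth order. Thus Observations 4.1 and 4.2, and all signatures, are unchanged. Robots whose centres are more than $1$ apart remain disjoint.

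Lemma 3.4 therefore holds with $b=0$ and without the distant cranks. The reduction in Section 3 now produces a rational length bound. ∎

### 7.3 Unlabelled discs and polygonal robots

**Observation 7.1.** The undecidability in Theorem 1.1 persists if any disc may be sent to any goal. Each group contributes less than $\frac12$ to $L$, and each disc starts more than $\frac12$ away from every goal but its own. A group that sends a disc to a different goal therefore exceeds its contribution, while every other group spends at least its own. So a motion of length at most $L$ uses the intended assignment.

**Observation 7.2.** Curved boundaries are essential. For convex polygonal robots with rational vertices, the set of configurations is a finite union of closed convex polyhedra, obtained by choosing a separating edge for each pair of robots. Straightening a co-motion between two visits to the same polyhedron does not lengthen it. So some optimal co-motion has at most one straight piece per polyhedron. The statement $d(S,T)\le a$ is then a first-order sentence about the reals, and is decidable.

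## 8 Conclusions

Shortest coordinated motions of two discs have a finite description. For a large fixed number of discs they need not have one, and the optimal length admits neither a closed formula nor an algorithm that compares it with $a+b\pi$. No obstacles are needed. The source of the difficulty is already present in the two-disc problem: optimality leaves a touching pair free to choose its motion, while forcing it to integrate that choice.

Three questions remain. The first is the smallest number of discs for which a finite description fails; we do not know whether three discs have one. The second is whether $d(S,T)\le a$ is decidable for discs when $a$ is rational. Our reduction needs the exact value of the bound, and for discs this value contains a positive sum of angles. The third is whether undecidability persists when the discs are well separated in both the initial and the goal configuration.
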